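\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gpa}{\Gamma_{\mathrm{pa}}(q)}
\newcommand{\bs}{\backslash}
\newcommand{\e}{\mathbf{e}}

\title{Sarnak's density hypothesis for paramodular groups of every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq2$ and let $q$ be square-free. We count the discrete eigenforms for the paramodular group of level $q$ in $\SO(n+1,n)$ that miss temperedness by at least $\sigma$. Their number is $O(q^{n-2\sigma+\epsilon})$ for $\sigma\leq\frac12$ and $O(q^{n-\lceil\sigma+1/2\rceil+\epsilon})$ for $\sigma\geq\frac12$, and the second exponent is attained for prime $q$. This goes beyond Sarnak's density hypothesis in every rank. The proof combines Arthur's classification with a new large sieve inequality for symplectic cusp forms on $\GL_{2n}$ of arbitrary conductor. The Lapid--Mao conjecture is not needed.
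\end{abstract}

\maketitle

\section{Introduction}

The discrete spectrum of a classical group contains many non-tempered forms, and it would contain them even if the Ramanujan conjecture for $\GL_n$ were known. Sarnak's density hypothesis \cite{SX} asks that they be scarce, with a power saving proportional to their distance from the tempered spectrum. For the spherical spectrum this is known for several families of congruence subgroups of $\GL_n$, see \cite{Bl,AB,ABN}. Assing \cite{As} proved it for the paramodular subgroups of $\Sp_4$. Here we treat paramodular groups of arbitrary rank. We also find the true growth exponent throughout the range in which non-tempered forms are expected to lie.

\subsection{The main results}

Let $L_q$ be the lattice $\Z^{2n+1}$ with the quadratic form $x_1y_1+\dots+x_ny_n+qz^2$. The paramodular group $\Gpa$ consists of the elements of $\SO(L_q)$ with trivial spinor norm. For $n=2$ and square-free $q$ this is the classical paramodular group modulo $\pm1$. Put
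\[
X_q=\Gpa\bs\SO(n+1,n)^{\circ}/(\SO(n+1)\times\SO(n)).
\]
For $n\geq2$ and square-free $q$ we have $\mathrm{Vol}(X_q)\asymp q^n$.

A joint eigenfunction $\varpi\in L^2(X_q)$ of the invariant differential operators has a spectral parameter $\mu_\varpi\in\C^n$. It is purely imaginary exactly when $\varpi$ is tempered, and it equals $(n-\frac12,\dots,\frac12)$ for the constant function. Put $\sigma_\varpi=\max_j|\Re\mu_\varpi(j)|$. Let $N_q(\sigma;M)$ be the dimension of the span of the eigenfunctions with $\|\mu_\varpi\|\leq M$ and $\sigma_\varpi\geq\sigma$. The density hypothesis is the estimate
\begin{equation}\label{eq:hyp}
N_q(\sigma;M)\ll_{M,\epsilon}\mathrm{Vol}(X_q)^{1-\frac{\sigma}{n-1/2}+\epsilon}\asymp q^{\,n-\frac{2n}{2n-1}\sigma+n\epsilon}.
\end{equation}

\begin{theorem}\label{th:main}
Let $n\geq2$ and let $q$ be square-free. Then
\[
N_q(\sigma;M)\ll_{n,M,\epsilon}
\begin{cases}
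q^{\,n-2\sigma+\epsilon}&\text{if }0\leq\sigma\leq\frac12,\\
q^{\,n-\lceil\sigma+1/2\rceil+\epsilon}&\text{if }\frac12\leq\sigma\leq n-\frac12.
\end{cases}
\]
In particular \eqref{eq:hyp} holds. Conversely, if $M\geq M_0(n)$ and $q$ is a sufficiently large prime, then
\[
N_q(\sigma;M)\gg_n q^{\,n-\lceil\sigma+1/2\rceil}\qquad\text{for all }\tfrac12\leq\sigma\leq n-\tfrac12.
\]
\end{theorem}

For $\sigma\leq\frac12$ the exponent saved is $2-\frac1n$ times the one in \eqref{eq:hyp}. The lower bound at $\sigma=\frac12$ shows that the slope $2$ cannot be increased. The case $n=2$ recovers the main theorem of \cite{As}.

The heart of the matter is a statement about $\GL_{2n}$. A cuspidal representation $\Pi$ of $\GL_{2n}(\A)$ is \emph{symplectic} if $L(s,\Pi,\wedge^2)$ has a pole at $s=1$. Let $\mathcal F_{\rm sp}(q;M)$ be the set of unitary symplectic $\Pi$ of conductor $q$ such that $\Pi_\infty$ or $\Pi_\infty\otimes\mathrm{sgn}$ is spherical, with parameter $\mu\in\C^{2n}$ of norm at most $M$. Write $\sigma_\Pi=\max_j|\Re\mu_j|$, and let $\lambda_\Pi(m)$ be the Dirichlet coefficients of $L(s,\Pi)$.

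\begin{theorem}\label{th:sieve}
Let $n,q\geq1$ be arbitrary, and let $X,Z\geq1$ satisfy $XZ\leq q^{1-\epsilon}$. For all complex numbers $a_m$ we have
\[
\sum_{\Pi\in\mathcal F_{\rm sp}(q;M)}Z^{2\sigma_\Pi}\Big|\sum_{\substack{m\leq X\\(m,q)=1}}a_m\lambda_\Pi(m)\Big|^2\ll_{n,M,\epsilon}q^{n+\epsilon}\sum_m|a_m|^2.
\]
In particular, at most $O(q^{n-2\sigma+\epsilon})$ members of $\mathcal F_{\rm sp}(q;M)$ have $\sigma_\Pi\geq\sigma$.
\end{theorem}

\subsection{The methods}

In \cite{As} the generic spectrum is bounded by a Kuznetsov formula, following \cite{Bl}, and the remaining spectrum by Arthur's classification. The first step needs a lower bound for Whittaker coefficients, as predicted by Lapid and Mao \cite{LM}. In general rank we know of no reference that covers the forms to be counted. For instance, the recent theorem \cite{LMM} for symplectic and even orthogonal groups assumes temperedness at infinity. One might instead pass to $\GL_{2n}$. But symplectic forms make up only about the square root of the spectrum there, a difficulty pointed out in \cite{As}. The bound $q^{2n-1-4\sigma+\epsilon}$ of \cite{Bl} is weaker than $q^n$ as soon as $n\geq3$.

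We do work on $\GL_{2n}$, and we isolate the symplectic forms by taking the Shalika period of a Poincar\'e series. This is one side of the relative trace formula of Friedberg and Jacquet \cite{FJ}, for which Mao and Wan \cite{MW} recently proved the fundamental lemma. We make no comparison with $\SO_{2n+1}$. Instead we show directly that the spectral side is positive. There are four steps.
\begin{enumerate}
\item A divisibility argument shows that only the identity orbit contributes to the geometric side (Lemma~\ref{lm:geo}).
\item A Poincar\'e series is not cuspidal, so the unfolding of Jacquet and Shalika \cite{JS} produces degenerate terms. An invariant differential operator removes them, and it is positive on the spectrum that matters (Lemma~\ref{lm:unfold}). Degenerate terms of this kind are studied in \cite{IY}. The use of multipliers to remove unwanted terms is familiar from \cite{LV,BLZZ}.
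\item Eisenstein series contribute to the residue of the exterior square $L$-function. Schur's Pfaffian identity shows that they contribute a positive measure (Lemma~\ref{lm:eis}).
\item The local weights of oldforms are Pfaffians attached to finite Blaschke products. They are non-negative by Herglotz's theorem (Lemma~\ref{lm:padic}).
\end{enumerate}
The passage from Theorem~\ref{th:sieve} to the full spectrum follows the plan of \cite{As}.

\subsection{Further discussion}

For cohomological representations, the endoscopic classification was applied to the density hypothesis in \cite{MaS,EGG}. The relation between spherical density and lattice point counting is studied in \cite{GK,Lu}. Some comments on the scope of our results are in order.

\begin{itemize}
\item Theorem~\ref{th:main} rests on Arthur's classification \cite{Ar} for split $\SO_{2n+1}$. It therefore shares the dependence of that work on the twisted weighted fundamental lemma, see \cite{AGIKMS}. Theorem~\ref{th:sieve} does not use the classification.
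\item Square-freeness is needed only to pass from paramodular vectors to conductors, in Section~\ref{sec:arthur}. The analytic part of the argument works for every $q$.
\item Rankin--Selberg methods \cite{LP} give density bounds for arbitrary families on $\GL_{2n}$. For cuspidal $\Pi$ they are stronger than Theorem~\ref{th:sieve} when $\sigma$ is close to $\frac12$. For small $\sigma$ and $n\geq2$ they do not reach the bound $q^n$.
\item We do not track the dependence on $M$.
\end{itemize}

\section{Notation and preliminaries}

All implied constants may depend on $n$. The letter $C$ denotes a constant that may change from line to line.

\subsection{Matrices and subgroups}

Let $G=\GL_{2n}$, with centre $Z_G$, upper unitriangular subgroup $U$ and standard maximal compact subgroup $K=\prod_vK_v$. Let $P$ be the group of matrices with last row $(0,\dots,0,1)$. Let $K_0(q)\subseteq G(\widehat\Z)$ consist of the matrices with last row $\equiv(0,\dots,0,*)$ modulo $q$. For a subgroup $H\supseteq Z_G$ put $[H]=Z_G(\A)H(\Q)\bs H(\A)$.

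For $g\in G(\Q_v)$ let $\|g\|_v$ be the operator norm of $\wedge^ng$ divided by $|\det g|_v^{1/2}$. This is submultiplicative, and $\|g^{-1}\|_v=\|g\|_v$.

Define $\xi\in\mathrm{Mat}_{2n}$ by $\xi\e_{2j}=\e_{2j-1}$ and $\xi\e_{2j-1}=0$. It makes $\Q^{2n}$ a free module of rank $n$ over $\Q[\xi]$, where $\xi^2=0$. The \emph{Shalika group} $S$ is the centralizer of $\xi$, so $S(\Q)=\GL_n(\Q[\xi])$. Its elements are
\[
h=(1+Y\xi)g,\qquad Y\in\mathrm{Mat}_n,\quad g\in\GL_n.
\]
Here $\GL_n$ is embedded by $g\mapsto g\otimes1_2$. Thus $\mathrm{diag}(a_1,\dots,a_n)$ becomes $\mathrm{diag}(a_1,a_1,\dots,a_n,a_n)$. We put $\nu(h)=|\det g|$. For a function $\Phi$ on row vectors of length $n$, we write $\Phi(h)$ for its value at the last row of $g$.

\subsection{Measures and characters}

Let $\psi$ be the standard character of $\Q\bs\A$, and set
\[
\psi_U(u)=\psi\Big(\sum_iu_{i,i+1}\Big),\qquad\psi_S((1+Y\xi)g)=\psi(\mathrm{tr}\,Y).
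\]
These characters agree on $S\cap U$. At finite places the integral points of all groups have volume one, and so do the adelic quotients of unipotent groups. Let $\delta$ be the modulus character of the Borel subgroup of $G$. At every place,
\begin{equation}\label{eq:iwa}
\int_{(S\cap U)\bs S}f(h)\,dh=\iiint f(a(1+Y\xi)k)\,\delta^{-1/2}(a)\,dY\,d^\times a\,dk.
\end{equation}
Here $a$ runs over the diagonal torus of $\GL_n$, $Y$ over strictly lower triangular matrices, and $k$ over $K_v\cap\GL_n$. The next observation is taken from \cite{JS}.

\begin{lemma}\label{lm:iwa}
Let $Y$ be strictly lower triangular. Let $1+Y\xi=u\,\mathrm{diag}(t_1,\dots,t_{2n})\,k$ be an Iwasawa decomposition inside $\GL_{2n-1}(\Q_v)$, so that $t_{2n}=1$. Then $|t_{2j}|\leq1\leq|t_{2j-1}|$ for all $j$. Moreover, $T=\prod_j|t_{2j-1}|$ is at least the absolute value of every entry of $Y$.
\end{lemma}

\begin{proof}
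The number $|t_i|$ is the distance from row $i$ to the span of the later rows. Even rows are standard basis vectors, and so are odd columns. This gives the first claim. The entry $Y_{jl}$ is a maximal minor of the rows $2j-1,\dots,2n$. Hence $|Y_{jl}|\leq|t_{2j-1}\cdots t_{2n}|\leq T$.
\end{proof}

Note that $T^{-1}\leq|t_i|\leq T$ and $\prod_j|t_{2j-1}/t_{2j}|=T^2$. Suppose that $v=p$, and that $f$ is left $(U,\psi_U)$-equivariant and right $K_0(p^e)$-invariant. On the torus $f$ is supported where $|t_i/t_{i+1}|\leq1$ for all $i$. Therefore
\begin{equation}\label{eq:integral}
f(a(1+Y\xi))=0\quad\text{unless $Y$ is integral.}
\end{equation}

\section{Orbits of the Shalika group}

\subsection{Relevant orbits}

For $1\leq k\leq2n$ let $U_k$ be the unipotent radical of the standard parabolic subgroup of type $(2n-k,1,\dots,1)$. Put
\[
Q_k=\GL_{2n-k}\ltimes U_k\subseteq P,\qquad\psi_k(u)=\psi\Big(\sum_{i>2n-k}u_{i,i+1}\Big)\quad(u\in U_k(\A)).
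\]
In particular $Q_{2n}=U$ and $\psi_{2n}=\psi_U$.

\begin{lemma}\label{lm:orbit}
Let $\gamma\in P(\Q)$. Suppose that $\psi_k(u)=\psi_S(\gamma^{-1}u\gamma)$ for all $u\in U_k(\A)\cap\gamma S(\A)\gamma^{-1}$. Then $k$ is even and $\gamma\in Q_k(\Q)(S\cap P)(\Q)$.
\end{lemma}

\begin{proof}
Put $\xi'=\gamma\xi\gamma^{-1}$, and let $x_1,\dots,x_{2n}$ be the coordinate forms. Then $x_{2n}\xi'=0$. Let $N\in\mathrm{Lie}\,U_k$ commute with $\xi'$. By hypothesis, $\sum_{i>2n-k}N_{i,i+1}$ is the coefficient of $\xi'$ in the trace of $N$ over $\Q[\xi']$.

First take $N=\xi'v\otimes x_{2n}$ for a vector $v$. Its trace is $x_{2n}(v)\xi'$. This rules out $k=1$ and shows that $x_{2n-1}\xi'=x_{2n}$. Hence $V'=\langle\e_1,\dots,\e_{2n-2}\rangle$ is $\xi'$-stable. After conjugating by $U_2(\Q)$ we may assume $\xi'\e_{2n}=\e_{2n-1}$. Being a direct summand, $V'$ is free over $\Q[\xi']$. So if $k=2$, an element of $\GL(V')$ conjugates $\xi'$ to $\xi$.

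If $k\geq3$, take $N=v\otimes x_{2n}+\xi'v\otimes x_{2n-1}$ with $v\in V'$. Its trace is zero, so $x_{2n-2}\xi'$ vanishes on $V'$. We can now repeat the argument with $V'$ and $k-2$. By induction, $k$ is even and $\xi'$ is $Q_k(\Q)$-conjugate to $\xi$.
\end{proof}

\subsection{The period of a Poincar\'e series}

The Shalika period of $\varphi\in C_c^\infty([G])$ is
\[
\mathcal S(\varphi)=\int_{[S]}\varphi(h)\overline{\psi_S(h)}\,dh.
\]
Let $F$ be a smooth function on $G(\A)$ with $F(zug)=\psi_U(u)F(g)$. Assume that it is supported in $Z_G(\A)U(\A)\Omega$ for a compact set $\Omega$. Then the Poincar\'e series
\[
P_F(g)=\sum_{\gamma\in Z_G(\Q)U(\Q)\bs G(\Q)}F(\gamma g)
\]
lies in $C_c^\infty([G])$.

\begin{lemma}\label{lm:geo}
Suppose that every $\omega\in\Omega$ satisfies $\omega_p\in K_0(q)$ for $p\mid q$ and $\prod_{v\nmid q}\|\omega_v\|_v<q$, where $v=\infty$ is included. Then
\[
\mathcal S(P_F)=\int_{Z_G(\A)(S\cap U)(\A)\bs S(\A)}F(h)\overline{\psi_S(h)}\,dh.
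\]
\end{lemma}

\begin{proof}
Since $[S]$ has finite volume and $P_{|F|}$ is bounded, we may arrange the sum by the double cosets $Z_G(\Q)U(\Q)\gamma S(\Q)$. Suppose that $\gamma h=zu\omega$ with $h\in S(\A)$ and $\omega\in\Omega$.

For a set $I$ of $n$ rows let $m_I$ be the minor formed from these rows and the odd columns. Let $I$ be the set of positions at which a non-zero vector of $\gamma\cdot\mathrm{im}\,\xi$ can have its last non-zero coordinate. Then $m_I(\gamma)\in\Q^\times$, and $m_I(u'\gamma)=m_I(\gamma)$ for all $u'\in U(\A)$. The function $|m_I|/|\det|^{1/2}$ is right $S(\A)$-invariant. So the product formula gives
\[
\prod_v|m_I(\omega_v)|_v\,|\det\omega_v|_v^{-1/2}=1.
\]
If $2n\in I$, then the factor at $p\mid q$ is at most $|q|_p$, and the other factors are at most $\|\omega_v\|_v$. This contradicts the hypothesis.

Thus the last row of $\gamma$ annihilates $\mathrm{im}\,\xi$. The group $S(\Q)$ is transitive on non-zero rows with this property, so we may take $\gamma\in P(\Q)$. Now integrate first over the adelic quotient of $S\cap\gamma^{-1}U\gamma$. By Lemma~\ref{lm:orbit} with $k=2n$, only the identity coset survives.
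\end{proof}

\subsection{Unfolding without cuspidality}

Let $\Phi$ be a Schwartz function on $\A^n$, and let $\Re s$ be large. For $\varphi\in C_c^\infty([G])$ and for a Whittaker function $W$ put
\[
I(s,\varphi,\Phi)=\int_{(S\cap P)(\Q)\bs S(\A)}\varphi\,\overline{\psi_S}\,\Phi\,\nu^s\,dh,\qquad
J(s,W,\Phi)=\int_{(S\cap U)(\A)\bs S(\A)}W\,\overline{\psi_S}\,\Phi\,\nu^s\,dh.
\]
The local versions of $J$ are denoted by $J_v$. The first integral is that of $\varphi\overline{\psi_S}$ over $[S]$ against the mirabolic Eisenstein series of $\GL_n$. By Mahler's criterion $\varphi$ has compact support on $[S]$. So $I$ continues meromorphically, is holomorphic for $\Re s>1$, and satisfies
\begin{equation}\label{eq:res}
\lim_{s\to1}(s-1)I(s,\varphi,\Phi)=c_n\widehat\Phi(0)\,\mathcal S(\varphi),\qquad c_n>0.
\end{equation}

We identify the centre of the enveloping algebra of $G(\R)$ with the symmetric polynomials in $\mu\in\C^{2n}$, and we define
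\begin{equation}\label{eq:R}
R_s(\mu)=\prod_{\substack{I\subseteq\{1,\dots,2n\}\\0<|I|<2n,\ |I|\text{ even}}}\Big(\sum_{i\in I}\mu_i+\frac{|I|}2s\Big).
\end{equation}
Write $W_k(\varphi)(g)=\int_{U_k(\Q)\bs U_k(\A)}\varphi(ug)\overline{\psi_k(u)}\,du$. Then $W(\varphi)=W_{2n}(\varphi)$ is the Whittaker coefficient.

\begin{lemma}\label{lm:unfold}
For $\varphi\in C_c^\infty([G])$ and large $\Re s$ we have $I(s,R_s\varphi,\Phi)=J(s,W(R_s\varphi),\Phi)$.
\end{lemma}

\begin{proof}
Expand $\varphi$ in Fourier series along one column after another, keeping the constant terms. This gives
\begin{equation}\label{eq:fourier}
\varphi(g)=\sum_{k=1}^{2n}\ \sum_{\gamma\in Q_k(\Q)\bs P(\Q)}W_k(\varphi)(\gamma g).
\end{equation}

We first check convergence. Let $y\in P(\A)$ have Iwasawa coordinates $a_1,\dots,a_{2n}=1$, let $\kappa\in K$, and suppose that $W_k(\varphi)(y\kappa)\neq0$. Since $\varphi$ has compact support,
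\[
|a_{2n-j+1}\cdots a_{2n}|\gg|\det y|^{j/2n}\qquad(1\leq j\leq2n).
\]
In particular $|\det y|\ll1$. Since $\varphi$ is smooth, $W_k(\varphi)(y\kappa)\ll_A\Lambda^{-A}$ for every $A$, where $\Lambda=\prod_{i>2n-k}(1+|a_i/a_{i+1}|)$. By reduction theory for $\GL_{2n-k}$ we may change $y$ by $Q_k(\Q)$ so that $|a_i|\gg|a_{i+1}|$ for $i<2n-k$. These inequalities bound every $|a_i|^{\pm1}$ by $O((\Lambda/|\det y|)^C)$. Hence $Q_k(\Q)y$ contains an element of adelic height $O((\Lambda/|\det y|)^C)$.

For any $y$, there are $O(H^C)$ elements $\gamma\in P(\Q)$ such that $\gamma y$ has height at most $H$. It follows that at $g=y\kappa$ the sum of the absolute values in \eqref{eq:fourier} is $O(|\det y|^{-C})$, and that it vanishes for large $|\det y|$. Now $S(\A)=Z_G(\A)(S\cap P)(\A)(K\cap S(\A))$, and the part of $(S\cap P)(\Q)\bs(S\cap P)(\A)$ with $\nu=1$ has finite volume. So for large $\Re s$ we may insert \eqref{eq:fourier} into $I$ and unfold. By Lemma~\ref{lm:orbit},
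\[
I(s,\varphi,\Phi)=\sum_{j=1}^n\mathcal D_j(W_{2j}(\varphi)),\qquad
\mathcal D_j(f)=\int_{(Q_{2j}\cap S)(\Q)(U_{2j}\cap S)(\A)\bs S(\A)}f\,\overline{\psi_S}\,\Phi\,\nu^s\,dh.
\]
The term $j=n$ is $J(s,W(\varphi),\Phi)$.

Let $j<n$, and put $z_t=\mathrm{diag}(t1_{2n-2j},1_{2j})\in S(\R)$ for $t>0$. This element centralizes $\GL_{2n-2j}$ and normalizes $U_{2j}\cap S$ with modulus $t^{2j(n-j)}$. It preserves $\psi_{2j}$, $\psi_S$ and $\Phi$, and $\nu(z_t)=t^{n-j}$. A change of variables gives
\begin{equation}\label{eq:equiv}
\mathcal D_j\big(t^{-2j(n-j)}f(z_t\,\cdot\,)\big)=t^{-(n-j)s}\,\mathcal D_j(f).
\end{equation}

The function $W_{2j}(\varphi)$ is a Whittaker coefficient on $\GL_{2j}$ of the constant term of $\varphi$ along the parabolic subgroup of type $(2n-2j,2j)$. The centre of the enveloping algebra of the Levi factor acts on constant terms from the left. We normalize this action by the square root of the modulus character, whose value at $z_t$ is $t^{2j(n-j)}$. By Harish-Chandra, $W_{2j}(R_s\varphi)=R_sW_{2j}(\varphi)$, where on the right $R_s$ is viewed in this larger algebra. There it factors as
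\[
R_s=(\mathcal H+(n-j)s)R',\qquad\mathcal H=\mu_1+\dots+\mu_{2n-2j}.
\]
The operator $\mathcal H$ sends $f$ to the derivative of $t^{-2j(n-j)}f(z_t\,\cdot\,)$ at $t=1$.

Take $f=R'W_{2j}(\varphi)$. By the Iwasawa decomposition, $f$ and $\mathcal Hf$ are bounded by finite sums of functions $|W_{2j}(D\varphi)|$ with $D$ in the enveloping algebra of $G(\R)$. So we may differentiate \eqref{eq:equiv}, and we get $\mathcal D_j((\mathcal H+(n-j)s)f)=0$. Thus $\mathcal D_j(W_{2j}(R_s\varphi))=0$ for all $j<n$.
\end{proof}

\section{Automorphic preliminaries}

\subsection{Generic representations and their $L$-functions}

Fix $\varsigma\in\{0,1\}$. We consider cuspidal representations $\tau$ of $\GL_d(\A)$, $d\leq2n$, with conductor dividing $q$, central character trivial on $\R_{>0}$, and $\tau_\infty=\boxplus_i\mathrm{sgn}^\varsigma|\cdot|^{\mu_i}$. At all places their exponents are at most $\theta_0=\frac12-\frac1{4n^2+1}$ in absolute value \cite{LRS,MuS}. Fix $\theta\in(\theta_0,\frac12)$.

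We write $L^{(q)}$ for an Euler product over the primes not dividing $q$. A quantity is \emph{moderate} if it is $O((qT)^C)$ with $C=C(n)$, where $T\geq2$ bounds the archimedean parameters involved and $|s|$. We use the following facts.
\begin{itemize}
\item[(L1)] The number of $\tau$ with $\|\mu\|\leq T$ is moderate \cite{Br}.
\item[(L2)] In $\Re s\geq2\theta$ the functions $L^{(q)}(s,\tau\times\tau')$, $L^{(q)}(s,\tau,\wedge^2)$ and $L^{(q)}(s,\tau,\Sym^2)$ are holomorphic, apart from a simple pole at $s=1$. The pole occurs exactly when $\tau'\cong\tilde\tau$, when $\tau$ is symplectic, and when $\tau$ is orthogonal, respectively \cite{JS,MiS,BG,Ta}. With the pole removed, they are moderate there. This is the convexity bound, see \cite{GS} for boundedness in strips.
\item[(L3)] The function $L^{(q)}(s,\tau\times\tau')$ has no zeros in $\Re s\geq1$. After multiplication by $s-1$ in the polar case, its reciprocal is moderate on $\Re s=1$ \cite{Br}.
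\end{itemize}
The product of the exterior and symmetric square is $L^{(q)}(s,\tau\times\tau)$. Hence neither factor vanishes in $\Re s>1$. This allows us to use an argument of Littlewood in place of absolute convergence.

\begin{lemma}\label{lm:sym}
For $\Pi\in\mathcal F_{\rm sp}(q;M)$ we have $L^{(q)}(1,\Pi,\Sym^2)\ll_{M,\epsilon}q^\epsilon$.
\end{lemma}

\begin{proof}
Let $f(s)=L^{(q)}(s,\Pi,\Sym^2)$, and let $\eta>0$ be small. The function $\log f$ is holomorphic in $\Re s>1$ and bounded in $\Re s\geq3$. Consider discs with centre $4+it$, and put $q_t=q(2+|t|)$. By (L2) and the Borel--Carath\'eodory inequality, $\log f\ll_\eta\log q_t$ on the disc of radius $3-\eta/2$. The three circles theorem then gives $\log f(1+\eta+it)\ll_\eta(\log q_t)^{1-c}$ with $c=c(\eta)>0$. Thus $f(1+\eta+it)\ll_\eta q_t^\eta$. The Phragm\'en--Lindel\"of principle in $2\theta\leq\Re s\leq1+\eta$ yields $f(1)\ll_\eta q^{O(\eta)}$.
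\end{proof}

The part of the generic spectrum of $L^2([G])$ that concerns us consists of the representations
\[
\Pi_t=\tau_1|\cdot|^{it_1}\boxplus\dots\boxplus\tau_r|\cdot|^{it_r},\qquad t\in\mathfrak a_{\boldsymbol\tau}=\Big\{t\in\R^r:\sum_id_it_i=0\Big\},
\]
with trivial central character and conductor dividing $q$. Here $\boldsymbol\tau=(\tau_1,\dots,\tau_r)$, and $\tau_i$ lives on $\GL_{d_i}$ with $\sum d_i=2n$. Put
\[
\mathcal L(\Pi_t)=\prod_i\operatorname*{Res}_{s=1}L^{(q)}(s,\tau_i\times\tilde\tau_i)\prod_{i<j}|L^{(q)}(1+it_i-it_j,\tau_i\times\tilde\tau_j)|^2.
\]
The local Whittaker models carry the invariant norms $\|W_v\|^2=\int_{U\bs P}|W_v|^2$. Suppose that the cusp form or Eisenstein series attached to a vector $\phi\in\Pi_t$ has Whittaker coefficient $\prod_vW_v$, where $W_p$ is spherical and $W_p(1)=1$ for $p\nmid q$. Then the Rankin--Selberg and Langlands--Shahidi methods give
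\begin{equation}\label{eq:norm}
\|\phi\|^2=\kappa\,\mathcal L(\Pi_t)\prod_{v\mid q\infty}\|W_v\|^2.
\end{equation}
The constant $\kappa=q^{o(1)}$ is positive and depends only on $q$ and $(d_i)$. See \cite{FLO,JN}.

\subsection{The local weights}

For $p\nmid q$ let $\Phi_p$ be the indicator function of $\Z_p^n$. For the normalized spherical vector one has $J_p(s,W_p,\Phi_p)=L(s,\Pi_p,\wedge^2)$ by \cite{JS}.

Now let $p^e\|q$ with $e\geq1$. Let $\Phi_p$ be the indicator function of $(p^e\Z_p)^{n-1}\times\Z_p^\times$, divided by the volume of $K_0(p^e)\cap\GL_n(\Z_p)$. Then $\widehat\Phi_p(0)=1-p^{-n}$. For a local component $\Pi_p$ of one of the $\Pi_t$ put
\[
j_p(s,\Pi_p)=\sum_W\overline{W(1)}\,J_p(s,W,\Phi_p),
\]
where $W$ runs over an orthonormal basis of the $K_0(p^e)$-fixed Whittaker functions.

\begin{lemma}\label{lm:padic}
For $\Re s\geq1$ the weight $j_p(s,\Pi_{t,p})$ is continuous in $(s,t)$, holomorphic in $s$, and $O((e+1)^C)$. If $\Pi_p$ is self-dual, then $j_p(1,\Pi_p)\geq0$. If moreover $\Pi_p$ has conductor $p^e$, then $j_p(1,\Pi_p)\gg1$.
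\end{lemma}

\begin{proof}
\emph{Step 1: the space of oldforms.} Let $p^c$ be the conductor, and write $L(s,\Pi_p)=\prod_i(1-\alpha_ip^{-s})^{-1}$. The polynomial $D(x)=\prod_i(1-\alpha_ip^{-1/2}x)$ satisfies $|D|\asymp1$ on the closed unit disc. Put $r=2n-1$ and $d=e-c+r$. If $c>0$, then $\deg D\leq r$. So $\deg D\leq d$ in all cases.

Let $H^2$ be the Hardy space of the disc, and let $\delta_r$ be the modulus character of the Borel subgroup of $\GL_r$. The map
\[
W\mapsto\widehat W=\sum_{\lambda_1\geq\dots\geq\lambda_r\geq0}\widehat W_\lambda\;x^{\lambda_1+r-1}\wedge\dots\wedge x^{\lambda_r},\qquad
\widehat W_\lambda=W(\mathrm{diag}(p^\lambda,1))\,\delta_r^{-1/2}(p^\lambda),
\]
is an isometry from the fixed vectors into $\bigwedge^rH^2$. For the newvector, $\widehat W_\lambda$ is the Schur polynomial $s_\lambda(p^{-1/2}\alpha)$, see \cite{Ma}. By Cauchy's identity, $\widehat W$ is then the alternating function $\prod_{i<j}(x_i-x_j)/\prod_iD(x_i)$.

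By Reeder \cite{Re}, the fixed space is spanned by the images of the newvector under the Hecke operators of $\GL_r$ with exponents between $0$ and $e-c$. Linear combinations of these multiply $\widehat W$ by the symmetric polynomials of degree at most $e-c$ in each variable. So the image of our isometry is $\bigwedge^rV$, where
\[
V=\{f/D:\deg f<d\}.
\]
By \eqref{eq:iwa} and \eqref{eq:integral},
\begin{equation}\label{eq:Jp}
W(1)=\widehat W_0,\qquad J_p(s,W,\Phi_p)=\sum_{\lambda=(l_1,l_1,\dots,l_{n-1},l_{n-1},0)}\widehat W_\lambda\,p^{(1-s)|\lambda|/2}.
\end{equation}
The Taylor coefficients of a unit vector of $V$ are at most $1$. Beyond the index $d$ they decay exponentially, at a rate depending only on $n$. This gives the first assertion.

If $c=e$, then the fixed space is a line and there are at most $r$ parameters $\alpha_i$. The identities of Littlewood and Cauchy give
\[
j_p(1,\Pi_p)=\prod_{i,j}(1-\alpha_i\overline{\alpha_j}/p)\prod_{i<j}(1-\alpha_i\alpha_j/p)^{-1},
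\]
which has absolute value $\gg1$. It remains to prove non-negativity.

\emph{Step 2: a Pfaffian.} If $\Pi_p$ is self-dual, then $D$ has real coefficients. We have $V=H^2\ominus BH^2$ for the Blaschke product $B(x)=x^dD(1/x)/D(x)$. The matrix of the orthogonal projection onto $V$ has the generating function
\[
A(x,y)=\frac{1-B(x)B(y)}{1-xy}.
\]
Likewise $A'(x,y)=1+xyA(x,y)=\sum A'_{ki}x^ky^i$ is the reproducing kernel of $V'=\C\oplus xV$. The space $V'$ is stable under the backward shift.

The vector $\sum_W\overline{W(1)}\,\widehat W$ is the projection of $x^{r-1}\wedge\dots\wedge1$ to $\bigwedge^rV$. So by \eqref{eq:Jp}, $j_p(1,\Pi_p)$ is the sum of those minors of $(A'_{ki})$ whose columns are $0,\dots,2n-1$ and whose rows form $n$ disjoint pairs $\{k,k+1\}$. Here we have used that such a minor vanishes unless one of the pairs is $\{0,1\}$. Let $v_k=(A'_{k,0},\dots,A'_{k,2n-1})$. Expanding $\frac1{n!}(\sum_kv_k\wedge v_{k+1})^n$, we find
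\[
j_p(1,\Pi_p)=\mathrm{Pf}(\Omega_{ij})_{0\leq i,j<2n},\qquad\Omega_{ij}=\sum_k(A'_{k,i}A'_{k+1,j}-A'_{k+1,i}A'_{k,j}).
\]
Applying the reproducing property to the backward shifts of $A'(\cdot,z)$ and $A'(\cdot,y)$ gives
\[
\sum_{i,j}\Omega_{ij}y^iz^j=\frac{A'(y,z)-1}y-\frac{A'(z,y)-1}z=(z-y)A(y,z).
\]

\emph{Step 3: its sign.} Put $u=\frac{1+y}{1-y}$ and $w=\frac{1+z}{1-z}$, and view $\beta=\frac{1+B}{1-B}$ as a function of the new variable. Then
\[
(z-y)A(y,z)=\tfrac12(1-B(y))(1-B(z))\cdot\frac{w-u}{w+u}\,(\beta(u)+\beta(w)).
\]
Multiplication by $1-B$ and the change of variable both act on Taylor coefficients by triangular matrices with positive diagonal. So only the last kernel, expanded at $u=w=1$, affects the sign of the Pfaffian.

The function $\beta$ has positive real part and is real on the real axis. By Herglotz's theorem, $\beta=\int g_t\,d\varrho(t)$ for a finite positive measure $\varrho$ on $[0,\infty]$, where we write
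\[
g_t(u)=\frac{(1+t)u}{u^2+t},\qquad f_t(u)=\frac{u^2-t}{u^2+t}.
\]
One checks that $\frac{w-u}{w+u}(g_t(u)+g_t(w))=g_t(u)f_t(w)-f_t(u)g_t(w)$. Hence the Pfaffian is a positive multiple of $\int\mathcal W\,d\varrho^{\otimes n}$, where $\mathcal W(t_1,\dots,t_n)$ is the Wronskian of $g_{t_1},f_{t_1},\dots,g_{t_n},f_{t_n}$ at $u=1$.

Let the $t_i$ be distinct, positive and finite. The $2n$ functions are linearly independent, as their poles show. For each of them, the values at $0$ and $\infty$ add up to zero. After multiplication by $\prod_i(u^2+t_i)$ they therefore span the same space as
\[
u,\ u^2,\ \dots,\ u^{2n-1},\ u^{2n}-t_1\cdots t_n.
\]
The Wronskian of these polynomials at $1$ is $1+t_1\cdots t_n$ times that of $1,u,\dots,u^{2n-1}$. So it is not zero. Since $\mathcal W$ is symmetric and continuous, it does not change sign on $[0,\infty]^n$. Its sign does not depend on $B$. For $B(x)=x^{2n}$ the sum of minors equals $1$. Therefore $\mathcal W\geq0$.
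\end{proof}

We turn to the real place. Let $\mathcal U$ be the set of $\mu\in\C^{2n}$, taken up to permutation, with $\sum\mu_i=0$, $\overline\mu=-\mu$ and $|\Re\mu_i|\leq\theta_0$. Let $W_\mu$ be the Whittaker function of norm one in $\boxplus_i\mathrm{sgn}^\varsigma|\cdot|^{\mu_i}$ that transforms by $\det^\varsigma$ under $K_\infty$. For $D$ in the enveloping algebra and every $A$ there is the uniform estimate \cite{Ja,JN}
\begin{equation}\label{eq:whit}
DW_\mu(ak)\ll_{A,D}(2+\|\mu\|)^{C(A,D)}\,\delta^{1/2}(a)\,|\det(a/a_{2n})|^{-\theta}\prod_i(1+|a_i/a_{i+1}|)^{-A}.
\end{equation}

A \emph{test datum} is a triple $\mathfrak d=(F_\infty,D,\Phi_\infty)$. Here $D$ is as above, and $\Phi_\infty$ is a Schwartz function on $\R^n$. The function $F_\infty\in C_c^\infty(Z_GU\bs G(\R),\psi_U)$ transforms by $\det^\varsigma$ under $K_\infty$. Put
\[
j_{\mathfrak d}(s,\mu)=\langle F_\infty,W_\mu\rangle\,J_\infty(s,DW_\mu,\Phi_\infty).
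\]

\begin{lemma}\label{lm:arch}
For $\Re s>2\theta$ the weight $j_{\mathfrak d}$ is continuous and holomorphic in $s$. It is polynomially bounded in $\mu\in\mathcal U$, locally uniformly in $s$. For every $T_0$ there are finitely many test data $\mathfrak d_i$ such that $\Re\sum_ij_{\mathfrak d_i}(1,\mu)\geq\frac12$ whenever $\|\mu\|\leq T_0$.
\end{lemma}

\begin{proof}
Insert \eqref{eq:whit} into \eqref{eq:iwa}, and use the notation of Lemma~\ref{lm:iwa}. The factors with odd $i$ save an arbitrary power of $T$. This makes the $Y$-integral converge and absorbs all the $t_i$. What remains is the integral of $|a_n|^{n\Re s}\prod_{j<n}|a_j/a_n|^{\Re s-2\theta}$ against a function that decays rapidly in $a_n$ and in every $a_j/a_{j+1}$. This proves the first two assertions.

By \cite{JS,Be}, the continuous form $J_\infty(1,\cdot,\cdot)$ does not vanish identically on a unitary generic representation. The vectors $DW_\mu$ are dense in it. So for each $\mu$ there is a datum with $j_{\mathfrak d}(1,\mu)\neq0$. By compactness, finitely many weights $j_i=j_{\mathfrak d_i}(1,\cdot)$ have no common zero in $\|\mu\|\leq T_0$.

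Symmetric polynomials separate the points of $\mathcal U$, and on $\mathcal U$ they are closed under complex conjugation. By the Stone--Weierstrass theorem we can approximate $\overline{j_i}/\sum_l|j_l|^2$ by a symmetric polynomial $z_i$. Now replace $D_i$ by $z_iD_i$.
\end{proof}

\subsection{Arthur parameters of paramodular forms}\label{sec:arthur}

In this subsection $q$ is square-free and $G'=\SO(L_q\otimes\Q)$. Put $K_p^+=\SO(L_q\otimes\Z_p)$, and let $K_p'$ be the subgroup on which the spinor norm has even valuation. For $p\nmid q$ both groups are hyperspecial. For $p\mid q$ the index is $2$. In that case $K_p^+$ contains an Iwahori subgroup and representatives of the whole Weyl group. So for every $p$,
\begin{equation}\label{eq:good}
G'(\Q_p)=B'(\Q_p)K_p^+,
\end{equation}
where $B'$ is the standard Borel subgroup. The group $K_p^+$ meets a standard Levi subgroup in a product of groups $\GL_d(\Z_p)$ and the analogue of $K_p^+$ in lower rank.

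Let $K_\infty^+$ be a maximal compact subgroup of $G'(\R)$, with identity component $K_\infty'$. By strong approximation for the spin group, $X_q=G'(\Q)\bs G'(\A)/\prod_vK_v'$.

By Arthur \cite[Theorem~1.5.2]{Ar}, the discrete spectrum of $G'$ is a direct sum over parameters
\[
\Psi=(\tau_1\boxtimes S_{b_1})\boxplus\dots\boxplus(\tau_r\boxtimes S_{b_r}),\qquad\sum_id_ib_i=2n.
\]
Here $S_b$ is the $b$-dimensional irreducible representation of $\mathrm{SL}_2$, and the summands are distinct. Each $\tau_i$ is a self-dual cuspidal representation of $\GL_{d_i}$, symplectic for odd $b_i$ and orthogonal for even $b_i$. We call $\Psi$ \emph{generic} if all $b_i=1$. The part belonging to $\Psi$ is the sum of those tensor products of members of the local packets whose characters multiply to Arthur's sign character.

We need three further facts.
\begin{itemize}
\item[(A1)] The $p$-adic packets are multiplicity free \cite{Mo}.
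\item[(A2)] The Langlands parameter $\phi_{\Psi_v}$ has the same infinitesimal character as the parameter of any member of the local packet, and lies in the closure of its orbit. See \cite{HLLZ} for finite $v$ and \cite{ABV,AAM} for $v=\infty$. Packets for non-unitary $\Psi_v$ are defined by parabolic induction, which preserves this property.
\item[(A3)] The local packet contains the $L$-packet of $\phi_{\Psi_v}$, compatibly with characters \cite[Proposition~7.4.1]{Ar}.
\end{itemize}

Let $\omega$ be the non-trivial unramified quadratic character of $\Q_p^\times$.

\begin{lemma}\label{lm:local}
Let $p\mid q$, and let $\pi$ be an irreducible representation of $G'(\Q_p)$ with a non-zero $K_p^+$-fixed vector. Then its Langlands parameter is a sum of unramified characters and at most one copy of $\omega\boxtimes S_2$.
\end{lemma}

\begin{proof}
The representation $\pi$ is a subquotient of a representation induced from essentially square-integrable data, and these data determine its parameter. By \eqref{eq:good}, the $\GL$-factors are spherical, so they are unramified characters. The remaining factor $\pi_0$ lives on $\SO_{2m+1}$ and again has a $K_p^+$-fixed vector. Suppose that $m\geq1$.

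Embed $\pi_0$ into an unramified principal series $\chi_1\times\dots\times\chi_m\rtimes1$, and write $|\chi_i|=|\cdot|^{e_i}$. Its $K_p^+$-fixed vectors form a line. An intertwining operator that does not kill this line gives another embedding of $\pi_0$. The theory for $\GL_2$ and $\mathrm{PGL}_2$ therefore permits two moves.
\begin{itemize}
\item We may exchange $\chi_i$ and $\chi_{i+1}$ unless $\chi_{i+1}=\chi_i|\cdot|$.
\item If $e_m>0$, we may invert $\chi_m$ unless $\chi_m=\omega|\cdot|^{1/2}$.
\end{itemize}
The first move lets us arrange $e_1\leq\dots\leq e_m$. By Casselman's criterion $e_1>0$. So all exponents are positive, in every embedding. The second move now forces $\chi_m=\omega|\cdot|^{1/2}$. Then all $e_i$ lie in $(0,\frac12]$, and any $\chi_i$ can be moved to the last position. Hence $\chi_i=\omega|\cdot|^{1/2}$ for all $i$. A discrete parameter is multiplicity free, so $m=1$ and $\pi_0$ has parameter $\omega\boxtimes S_2$.
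\end{proof}

\begin{lemma}\label{lm:param}
Suppose that $\Psi$ contributes to $L^2_{\rm disc}(X_q)$. Then each $\tau_{i,\infty}$ is spherical up to a twist by $\mathrm{sgn}$, and $\prod_i\mathrm{cond}(\tau_i)^{b_i}$ divides $q$. The contribution has dimension $O(q^\epsilon)$. For each eigenform $\varpi$ in it, the multiset $\{\pm\mu_\varpi(j)\}$ consists of the numbers
\[
\mu+\tfrac{b_i+1}2-l,\qquad1\leq l\leq b_i,
\]
where $\mu$ runs over the parameters of $\tau_{i,\infty}$ and $1\leq i\leq r$.
\end{lemma}

\begin{proof}
Let $\pi$ contribute. Up to a quadratic twist, which is unramified if $v$ is finite, each $\pi_v$ has a $K_v^+$-fixed vector. At infinity the parameter of $\pi_\infty$ is thus a sum of characters $\mathrm{sgn}^\varsigma|\cdot|^{\pm\mu_\varpi(j)}$ with a common $\varsigma$. Its orbit is closed. By (A2) it equals $\phi_{\Psi_\infty}$, which gives the first and last assertions.

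At $p$, the parameter of $\pi_p$ is trivial on inertia and has monodromy of rank at most $v_p(q)$. For $p\mid q$ this is Lemma~\ref{lm:local}. By (A2) the same holds for $\phi_{\Psi_p}$, whose monodromy has rank $\sum_ib_iv_p(\mathrm{cond}(\tau_i))$.

For $p\mid q$, all possible $\pi_p$ are subquotients of one unramified principal series. By \eqref{eq:good} its $K_p'$-fixed space has dimension $2$. For $p\nmid q$ the dimension is $1$. At infinity $\Psi_\infty$ is built from characters, so its packet is induced from one of finitely many packets. With (A1) we get the bound $O(\prod_{p\mid q}2)$ for the dimension.
\end{proof}

\section{The density theorem}

\subsection{The generic contribution}

In this subsection $q$ is arbitrary. We first find out what a family of Eisenstein series contributes to the residue at $s=1$.

\begin{lemma}\label{lm:eis}
For each $\boldsymbol\tau$ there is a positive measure $\mathfrak m_{\boldsymbol\tau}$ on $\{t\in\mathfrak a_{\boldsymbol\tau}:\Pi_t\text{ is self-dual}\}$ such that
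\begin{equation}\label{eq:limit}
\lim_{\eta\to0^+}\eta\int_{\mathfrak a_{\boldsymbol\tau}}f(\eta,t)\,\frac{L^{(q)}(1+\eta,\Pi_t,\wedge^2)}{\mathcal L(\Pi_t)}\,dt=\int f(0,t)\,d\mathfrak m_{\boldsymbol\tau}(t)
\end{equation}
for every continuous $f$ on $[0,1]\times\mathfrak a_{\boldsymbol\tau}$ that decays rapidly in $t$. Uniformly in $\eta$, the expression under the limit is
\[
\ll\sup_{\eta,t}|f(\eta,t)|\,\big(q(2+\|\mu(\Pi_t)\|)\big)^{C},\qquad C=C(n).
\]
\end{lemma}

\begin{proof}
Put $z_j=\frac\eta2+it_j$. Then
\[
L^{(q)}(1+\eta,\Pi_t,\wedge^2)=\prod_iL^{(q)}(1+2z_i,\tau_i,\wedge^2)\prod_{i<j}L^{(q)}(1+z_i+z_j,\tau_i\times\tau_j).
\]
Call $O\subseteq\{1,\dots,r\}$ a \emph{block} if $O=\{i\}$ with $\tau_i$ symplectic, or if $O=\{i,j\}$ with $i\neq j$ and $\tau_j\cong\tilde\tau_i$. Put $z_O=\sum_{i\in O}z_i$. By (L2) and (L3), the quotient in \eqref{eq:limit} equals
\[
\rho(z)=\prod_{\substack{i<j\\\tau_i\cong\tau_j}}(z_i-z_j)^2\prod_{O}z_O^{-1}
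\]
times a moderate function that is continuous for $\eta\geq0$.

We claim that
\begin{equation}\label{eq:partial}
\rho(z)=\sum_{\mathcal P}a_{\mathcal P}(z)\prod_{O\in\mathcal P}z_O^{-1},
\end{equation}
where the $a_{\mathcal P}$ are polynomials and $\mathcal P$ runs over families of \emph{disjoint} blocks. Moreover, if a family that occurs covers $\{1,\dots,r\}$, then its singletons carry pairwise non-isomorphic $\tau_i$.

It suffices to treat the indices belonging to one class $\{\tau,\tilde\tau\}$. If $\tau\not\cong\tilde\tau$, the claim follows by expanding the Cauchy--Vandermonde determinant. If $\tau$ is orthogonal, it follows from Schur's Pfaffian identity
\[
\prod_{i<j}\frac{z_i-z_j}{z_i+z_j}=\sum_{\mathcal M}\pm\prod_{\{i,j\}\in\mathcal M}\frac{z_i-z_j}{z_i+z_j},
\]
in which $\mathcal M$ runs over the matchings that omit at most one index. If $\tau$ is symplectic, we use the same identity, followed for each matched pair by
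\[
\frac{(z_i-z_j)^2}{z_iz_j(z_i+z_j)}=\frac1{z_i}+\frac1{z_j}-\frac4{z_i+z_j}.
\]
The first two terms leave an index uncovered. This proves the claim.

Now fix $\mathcal P$, and write $z_O=\frac{|O|}2\eta+ix_O(t)$. If $\mathcal P$ does not cover, then the forms $x_O$ are linearly independent on $\mathfrak a_{\boldsymbol\tau}$. The corresponding integral grows at most like a power of $|\log\eta|$, so it does not contribute to the limit.

If $\mathcal P$ covers, then the $x_O$ satisfy exactly one relation, namely $\sum_Od_Ox_O=0$ with $d_O=d_i$ for $i\in O$. We substitute $x_O=\eta y_O$. The powers of $\eta$ cancel. By Young's inequality, the integral
\[
c_{\mathcal P}=\int_{\sum d_Oy_O=0}\ \prod_{O\in\mathcal P}\Big(\frac{|O|}2+iy_O\Big)^{-1}dy
\]
converges absolutely. By Fourier inversion it is a positive multiple of $\int_0^\infty\exp(-\frac w2\sum_Od_O|O|)\,dw$. So $c_{\mathcal P}>0$. Dominated convergence now gives the uniform bound. It also gives \eqref{eq:limit}, with $\mathfrak m_{\boldsymbol\tau}$ a sum of measures with continuous densities on the spaces
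\[
L_{\mathcal P}=\{t:x_O(t)=0\text{ for all }O\in\mathcal P\}.
\]
On these spaces $\Pi_t$ is self-dual.

It remains to find the sign of the densities. Let $t\in L_{\mathcal P}$ be in general position. Since the singletons of $\mathcal P$ are pairwise non-isomorphic, $x_{O'}(t)\neq0$ for every block $O'\notin\mathcal P$. Multiply \eqref{eq:partial} by $\prod_{O\in\mathcal P}z_O$ and let $\eta\to0$. Only the term $\mathcal P$ survives. Hence the density at $t$ is a positive multiple of
\[
\lim_{\eta\to0^+}\eta^{|\mathcal P|}\,L^{(q)}(1+\eta,\Pi_t,\wedge^2)/\mathcal L(\Pi_t).
\]
As $\Pi_t$ is unitary and self-dual, $L^{(q)}(s,\Pi_t,\wedge^2)$ is real for $s>1$. It has no zero or pole there and tends to $1$ as $s\to\infty$. So the limit is non-negative.
\end{proof}

Let $\mathfrak d=(F_\infty,D,\Phi_\infty)$ be a test datum, and put $\Phi=\prod_v\Phi_v$ and $F=\prod_vF_v$. Here $F_p$ is supported on $Z_G(\Q_p)U(\Q_p)K_0(p^{v_p(q)})$, and $F_p(zuk)=\psi_U(u)$.

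Let $\mathcal T=\mathcal T_\infty\mathcal T_{\rm fin}$, where $\mathcal T_{\rm fin}$ lies in the spherical Hecke algebra away from $q$. The operator $\mathcal T_\infty$ is convolution with a function in $C_c^\infty(Z_G\bs G(\R))$ that transforms by $\det^\varsigma$ under $K_\infty$ on both sides. Write $H(\Pi)$ for the eigenvalue of $\mathcal T$. The next result is a Kuznetsov formula for self-dual forms.

\begin{proposition}\label{pr:kuz}
There is a positive measure $\mathfrak m_q$ on the set of self-dual $\Pi_t$ such that, for all $\mathfrak d$ and $\mathcal T$,
\begin{equation}\label{eq:kuz}
\int R_1(\mu)\,j_{\mathfrak d}(1,\mu)\,H(\Pi)\,d\mathfrak m_q(\Pi)=c_n\,[G(\widehat\Z):K_0(q)]\,\widehat\Phi(0)\,\mathcal S(P_{R_1D\mathcal TF}).
\end{equation}
The mass of $\{\|\mu\|\leq T\}$ is moderate. Every $\Pi\in\mathcal F_{\rm sp}(q;M)$ with the given sign $\varsigma$ has mass $\gg_{M,\epsilon}q^{-\epsilon}$.
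\end{proposition}

\begin{proof}
Let $\varphi=D\mathcal TP_F$, and expand $W(R_s\varphi)$ spectrally. Only the $\Pi_t$ have non-zero Whittaker coefficients. The inner product of $P_F$ with an automorphic form unfolds to the inner product of $F$ with its Whittaker coefficient. So for large $\Re s$, Lemma~\ref{lm:unfold} and \eqref{eq:norm} give
\[
[G(\widehat\Z):K_0(q)]\,I(s,R_s\varphi,\Phi)=\sum_{\boldsymbol\tau}\int_{\mathfrak a_{\boldsymbol\tau}}R_s(\mu)\,j_{\mathfrak d}(s,\mu)\,H(\Pi_t)\prod_{p\mid q}j_p(s,\Pi_{t,p})\,\frac{L^{(q)}(s,\Pi_t,\wedge^2)}{\kappa\,\mathcal L(\Pi_t)}\,dt,
\]
with the usual normalization of $dt$. The function $H$ decays rapidly in $\mu$. By (L1)--(L3) and Lemmas~\ref{lm:padic} and \ref{lm:arch}, all other factors grow polynomially. This justifies the interchange of the integrals. It also shows that the identity persists for $\Re s>1$.

Multiply by $s-1$ and let $s\to1^+$. By \eqref{eq:res} and Lemma~\ref{lm:eis} we obtain \eqref{eq:kuz} with
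\[
\mathfrak m_q=\prod_{p\mid q}j_p(1,\Pi_p)\sum_{\boldsymbol\tau}\kappa^{-1}\mathfrak m_{\boldsymbol\tau}.
\]
The uniform bound in Lemma~\ref{lm:eis} allows us to take the limit inside the sum, and it bounds the mass of $\{\|\mu\|\leq T\}$. The measure is positive by Lemma~\ref{lm:padic}.

A symplectic cuspidal $\Pi$ has mass $\prod_{p\mid q}j_p(1,\Pi_p)/(\kappa L^{(q)}(1,\Pi,\Sym^2))$. The last assertion follows from Lemmas~\ref{lm:sym} and \ref{lm:padic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sieve}]
We treat the two values of $\varsigma$ separately. We may assume that $q$ is large in terms of $M$ and $\epsilon$, that $a_m=0$ unless $m\leq X$ and $(m,q)=1$, and that $\sum|a_m|^2=1$. It is enough to prove the bound $q^{n+O(\epsilon)}$.

\emph{The test function.} Choose a smooth permutation-invariant probability density on $\R^{2n}$, supported in $\|y\|_1\leq\min(\frac12,\frac1{10M})$. Let $h(\mu)$ be twice the mean of $e^{\langle\mu,y\rangle}$. Put $b=\lceil\epsilon\log q\rceil$ and $L=\lfloor\log Z\rfloor$, and define
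\[
H_\infty(\mu)=h(\mu)^{2b}\sum_{l=L+1}^{L+2n}\Big(\sum_ie^{l\mu_i}\Big)^2,\qquad
H_{\rm fin}(\Pi)=\sum_{m,m'}a_m\overline{a_{m'}}\,\lambda_\Pi(m)\lambda_\Pi(m').
\]
By the Paley--Wiener theorem for convex supports \cite{An}, $H_\infty$ is the eigenvalue of an operator $\mathcal T_\infty$. Its kernel is supported on the cosets $Z_GK_\infty e^yK_\infty$ with $\|y\|_1\leq b+2L+4n$. On these cosets $\|\cdot\|_\infty\leq e^{\|y\|_1/2}\ll Zq^{\epsilon/2}$. Similarly, $H_{\rm fin}$ is the eigenvalue of an operator $\mathcal T_{\rm fin}$ supported where $\prod_p\|\cdot\|_p\leq X$. Let $H=H_\infty H_{\rm fin}$.

\emph{The spectral side.} Let $\Pi$ be self-dual. Then the $\lambda_\Pi(m)$ are real, and $\overline\mu$ is a permutation of $\mu$. Hence $h(\mu)$ is real and $H(\Pi)\geq0$. The factors of $R_1(\mu)$ in \eqref{eq:R} are permuted by complex conjugation and have real part at least $1-2\theta_0$. So $R_1(\mu)$ is positive and $\gg1$.

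If also $\|\mu\|\leq M$, then $h(\mu)\geq1$. In that case Tur\'an's second main theorem \cite[Chapter~5]{Mon} gives
\[
H_\infty(\mu)\gg Z^{2\sigma_\Pi}(\log2Z)^{-4n}.
\]

Choose $T_0\geq M$, large in terms of $M$ and $\epsilon$, such that $|h(\mu)|\leq\|\mu\|^{-1}$ for $\mu\in\mathcal U$ with $\|\mu\|\geq T_0$. Take the test data $\mathfrak d_i$ of Lemma~\ref{lm:arch}, and add the corresponding identities \eqref{eq:kuz}.

A dyadic range $T\leq\|\mu\|\leq2T$ with $T\geq T_0$ contributes $O(q^{C(n)}T^{C'-2b})$, where $C'$ depends on the data but not on $q$. For large $q$ these ranges add up to $O(q^{C(n)}T_0^{-b})$. This is $O(1)$ if $T_0\geq e^{C(n)/\epsilon}$. On $\|\mu\|\leq T_0$ the integrand has non-negative real part, so we may keep only the atoms coming from $\mathcal F_{\rm sp}(q;M)$. Thus the sum in the theorem is
\begin{equation}\label{eq:almost}
\ll q^{2\epsilon}\Big(1+[G(\widehat\Z):K_0(q)]\max_i|\mathcal S(P_{F'})|\Big),
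\end{equation}
where $F'=R_1D\mathcal TF$ is formed with the datum $\mathfrak d_i$.

\emph{The geometric side.} Since $XZq^{\epsilon/2}\leq q^{1-\epsilon/2}$, Lemma~\ref{lm:geo} applies to $F'$. For each pair $m,m'$ the resulting integral is a product of local integrals. We evaluate these with \eqref{eq:iwa} and \eqref{eq:integral}.

For $p\mid q$ we get the volume of $K_0(q)\cap\GL_n(\Z_p)$. The product of these volumes with $[G(\widehat\Z):K_0(q)]$ is $q^n\prod_{p\mid q}(1+p^{-n})$.

For $p\nmid q$ we get $\sum_\lambda F_p'(p^\lambda)\delta^{-1/2}(p^\lambda)$, summed over $\lambda=(l_1,l_1,\dots,l_n,l_n)$ modulo the centre. This set of weights is stable under duality. By the Casselman--Shalika formula, the sum is the number of such highest weights in $\Sym^i\otimes\Sym^j$, where $i=v_p(m)$ and $j=v_p(m')$. By Pieri's rule the highest weights are $(i+j-l,l,0,\dots,0)$ with $0\leq l\leq\min(i,j)$. So the sum is $1$ if $i=j$, and $0$ otherwise. Altogether these places contribute $\sum|a_m|^2=1$.

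Finally consider the real place. The representation $L^2(Z_GU\bs G(\R),\psi_U)$ is tempered, because $U$ is amenable. So $\mathcal T_\infty$ acts on it with norm at most $\sup_{\Re\mu=0}|H_\infty(\mu)|\ll4^b\ll q^{2\epsilon}$. The function $\mathcal T_\infty F_\infty$ transforms by a character of $K_\infty$. Hence its Sobolev norms are controlled by powers of the Casimir operator, which commutes with $\mathcal T_\infty$. Thus every fixed Sobolev norm of $F'_\infty$ is $O(q^{2\epsilon})$. Sobolev's inequality and differentiation along the simple roots give
\[
F'_\infty(ak)\ll_Aq^{2\epsilon}\,\delta^{1/2}(a)\prod_i(1+|a_i/a_{i+1}|)^{-A}.
\]
Moreover $F'_\infty(ak)=0$ unless $\log|a_i/a_{i+1}|\ll\log q$ for all $i$. In \eqref{eq:iwa} the modulus characters cancel, and the $Y$-integral converges by Lemma~\ref{lm:iwa}. So the archimedean integral is $O(q^{2\epsilon}(\log q)^{n-1})$.

Therefore \eqref{eq:almost} is $\ll q^{n+O(\epsilon)}$. The last statement of the theorem is the case $X=1$, $Z=q^{1-\epsilon}$.
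\end{proof}

\subsection{The CAP and residual contribution}

Again let $q$ be square-free. We call a parameter \emph{admissible} if it satisfies the conditions on $\tau_{i,\infty}$ and on the conductors in Lemma~\ref{lm:param}, and if its archimedean parameter is bounded in terms of $M$. Let $\sigma_\Psi$ be the largest real part of this parameter.

\begin{lemma}\label{lm:count}
\leavevmode
\begin{enumerate}
\item Let $1\leq m\leq n$ and $0\leq\sigma\leq\frac12$. There are $O(q^{m-2\sigma+\epsilon})$ admissible generic parameters of dimension $2m$ with $\sigma_\Psi\geq\sigma$.
\item Let $\frac12\leq\sigma\leq n-\frac12$. There are $O(q^{n-\lceil\sigma+1/2\rceil+\epsilon})$ admissible parameters of dimension $2n$ with $\sigma_\Psi\geq\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), fix the dimensions $2m_i$ and the conductors $q_i$ of the summands. There are $O(q^\epsilon)$ choices. Order them so that $\sigma_{\tau_1}\geq\sigma$. Theorem~\ref{th:sieve} bounds the number of parameters by $O(q^\epsilon q_1^{-2\sigma}\prod_iq_i^{m_i})$. For $i>1$ we have $m_i\leq m-1\leq m-2\sigma$, and (1) follows.

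For (2), write $\Psi=\Psi_0\boxplus\Psi_1$, where $\Psi_1$ collects the summands with $b_i>1$. Let $2k$ be the dimension of $\Psi_1$. Since $q$ is square-free, the $\tau_i$ in $\Psi_1$ have conductor one. So there are $O_M(1)$ choices for $\Psi_1$. By (1) there are $O(q^{n-k+\epsilon})$ choices for $\Psi_0$.

The exponents of $\Psi_0$ are less than $\frac12$, so $\sigma_\Psi$ is attained in $\Psi_1$. A summand with $d_i=1$ has largest exponent $\frac{b_i-1}2\leq k-\frac12$. A summand with $d_i\geq2$ has exponents less than $\frac{b_i}2\leq\frac k2\leq k-\frac12$. Hence $k\geq\sigma+\frac12$.
\end{proof}

For the lower bound we need many generic parameters with root number $1$. We find them by the method of Lindenstrauss and Venkatesh \cite{LV}.

\begin{lemma}\label{lm:exist}
Let $1\leq m\leq n$, let $M$ be large in terms of $n$, and let $q$ be a large prime. There are $\gg q^m$ admissible generic parameters of dimension $2m$ with the following properties. They are spherical at infinity, and at $q$ they are a sum of $\omega\boxtimes S_2$ and unramified characters.
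\end{lemma}

\begin{proof}
For $m=1$ these are the even Maa\ss\ newforms of level $q$ with root number $1$, and the count is classical. Let $m\geq2$. We work in rank $m$ with forms invariant under $\prod_vK_v^+$.

A representation in the continuous spectrum is induced from a Levi subgroup $\GL_d\times\SO_{2m-2d+1}$ with $d\geq1$. By \eqref{eq:good}, the $\GL_d$-factor is unramified everywhere, so its central character is $|\cdot|^w$. Let $\alpha_i$ be the Satake parameters at $2$. Then some product of $d$ numbers $\alpha_i^{\pm1}$ equals $2^{-w}$, while $w$ is a sum of $d$ numbers $\pm\mu_j$, the indices being distinct in both cases. Take the product of these finitely many relations, and multiply it by a non-zero invariant Paley--Wiener function of $\mu$. The result is the spherical transform $\widehat f$ of a non-zero function $f\in C_c^\infty(G'(\R)\times G'(\Q_2))$. This function does not depend on $q$, and it annihilates the continuous spectrum.

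Consider the lattices $G'(\Q)\cap\prod_{p\neq2}K_p^+$ in $G'(\R)\times G'(\Q_2)$. They are irreducible and have covolume $\asymp q^m$, and the ambient group has higher rank and property (T). By \cite{GL} the quotients converge in the Benjamini--Schramm sense to the ambient group. So the support of $f$ injects at all points $x$ of a set of volume $\gg q^m$. At these points Parseval's identity reads
\[
\sum_\varpi|\widehat f(\varpi)|^2|\varpi(x)|^2=\|f\|_2^2,
\]
where $\varpi$ runs over an orthonormal basis of discrete eigenforms. Apply the same identity to the image of $f$ under the Casimir operator. It shows that, for large $M$, the terms with $\|\mu_\varpi\|>M$ contribute at most half. Integrating over $x$, we find $\gg q^m$ eigenforms with $\|\mu_\varpi\|\leq M$.

Since $q$ is prime, each parameter accounts for $O(1)$ eigenforms. Non-generic parameters have $\sigma_\Psi\geq\frac12$, so by Lemma~\ref{lm:count} there are $O(q^{m-1+\epsilon})$ of them. There are $O_M(1)$ parameters of conductor one. The remaining parameters are generic, so their packets are $L$-packets. They have the required form by Lemma~\ref{lm:local}.
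\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{lm:param}, $N_q(\sigma;M)$ is at most $O(q^\epsilon)$ times the number of admissible parameters with $\sigma_\Psi\geq\sigma$. For $\sigma\geq\frac12$ the upper bound is therefore Lemma~\ref{lm:count}(2). For $\sigma\leq\frac12$, the generic parameters number $O(q^{n-2\sigma+\epsilon})$ by Lemma~\ref{lm:count}(1). The others have $\sigma_\Psi\geq\frac12$ and number $O(q^{n-1+\epsilon})$, which is no larger. Finally, \eqref{eq:hyp} follows because $\frac{2n}{2n-1}\sigma\leq\min(2\sigma,\sigma+\frac12)$ for $0\leq\sigma\leq n-\frac12$.

For the lower bound put $k=\lceil\sigma+\frac12\rceil$. If $k=n$, the constant function suffices. Otherwise take one of the $\gg q^{n-k}$ parameters $\Psi_0$ given by Lemma~\ref{lm:exist} with $m=n-k$, and put
\[
\Psi=\Psi_0\boxplus(\mathbf 1\boxtimes S_{2k}).
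\]
The local root numbers of unramified characters and of $\omega\boxtimes S_2$ are $1$. So every summand of $\Psi_0$ has global root number $1$, and Arthur's sign character for $\Psi$ is trivial. Each $L$-packet of $\phi_{\Psi_v}$ consists of a single representation $\pi_v$, with trivial character. By (A3), $\pi=\otimes_v\pi_v$ occurs in the discrete spectrum.

For $v\neq q$ the representation $\pi_v$ is spherical. The standard module of $\pi_q$ is induced from unramified characters and the twist by $\omega$ of the Steinberg representation of $\SO_3$. It has a $K_q^+$-fixed vector, but no vector fixed by a hyperspecial subgroup. So the subquotient with a $K_q^+$-fixed vector has a ramified parameter. By Lemma~\ref{lm:local}, this parameter is a sum of $\omega\boxtimes S_2$ and unramified characters. It has the same infinitesimal character as $\phi_{\Psi_q}$, and hence equals $\phi_{\Psi_q}$. Thus the subquotient is $\pi_q$.

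So each $\Psi_0$ gives an eigenform $\varpi$ on $X_q$ with bounded spectral parameter and $\sigma_\varpi=k-\frac12\geq\sigma$. Different $\Psi_0$ give orthogonal eigenforms. Therefore $N_q(\sigma;M)\gg q^{n-k}$.
\end{proof}

\end{document}
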